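\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem*{theorem*}{Main Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\begin{center}
\large{Countable Lebesgue Spectrum for the Boca--Cobeli--Zaharescu Map}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Boca--Cobeli--Zaharescu map, the return map of the modular horocycle flow that generates the Farey sequences, has Lebesgue spectrum of countable multiplicity. The shear of this parabolic map is an integer-valued step function, so commutator methods do not apply to it. We give an abstract condition for absolute continuity that asks only for a logarithmic gain at each dyadic time scale. We then verify the condition using the distribution of primitive lattice points near the boundary of the section.
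\end{abstract}

\section{Introduction}

\subsection{Motivation}

Horocycle flows have countable Lebesgue spectrum \cite{Par}, and a basic problem in parabolic dynamics is to decide which non-algebraic systems retain this property. For smooth time-changes on compact surfaces, absolute continuity was proved in \cite{FU} and \cite{Tie}. Countable multiplicity was proved in \cite{FFK}, which also treats a class of Kochergin flows. Simonelli \cite{Sim} formulated general commutator conditions for absolute continuity and applied them to time-changes of unipotent flows and to skew products. All of these arguments use a differentiable shear of transverse arcs.

We study a reparametrization of the horocycle flow on the noncompact space $SL_2(\R)/SL_2(\Z)$ that has no such shear. Its clock advances by one unit at each visit to a section. Let
\[
\Omega=\{(a,b)\in(0,1]^2:a+b>1\},\qquad
T(a,b)=\Big(b,\,-a+\Big\lfloor\frac{1+a}{b}\Big\rfloor b\Big).
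\]
This is the BCZ map \cite{BCZ}. It preserves the probability measure $\vol=2\,da\,db$, and its periodic orbits list the denominators of the Farey sequences.

Boca and Zaharescu \cite{BZ} asked about its ergodic properties. Athreya and Cheung \cite{AC} identified $T$ as the return map of the horocycle flow to the lattices with a horizontal vector of length at most $1$, and deduced ergodicity and zero entropy. Cheung and Quas \cite{CQ} proved weak mixing. Recently, Artiles, Best and Bordignon \cite{ABB} proved mixing. These properties are all compatible with singular spectrum, and to our knowledge the spectral type of $T$ was unknown.

\subsection{Statement of results}

\begin{theorem*}
The operator $Uf=f\circ T$ has countable Lebesgue spectrum on the space $L^2_0(\Omega,\vol)$ of functions with zero average.
\end{theorem*}

In particular, $T$ is spectrally isomorphic to a Bernoulli shift. Theorem \ref{abstract} gives an abstract condition for absolute continuity. Theorem \ref{ac} verifies it for $T$, and Theorem \ref{mult} determines the maximal spectral type and the multiplicity.

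Our starting point is the observation, used in \cite{CQ}, that a small change of the initial point inserts or deletes a few returns. These returns correspond to primitive lattice points in a thin box. At frequency $\lambda$, a correlation is then multiplied by $e^{i\lambda\kappa}$, where $\kappa$ is a signed count of such points. We average this factor over a two-parameter family of perturbations.

At time $n$, we can treat primitivity as random only in regions of area less than $(\log n)^2$. The gain is therefore only a power of $\log n$, and Theorem \ref{abstract} is designed to use such a gain. Lattices with short vectors force us to use a box of area slightly \emph{larger} than $(\log n)^2$. A second averaging, in which the large regions cancel, closes this gap.

\begin{remark}
Let $d_i$ be the consecutive gaps of the Farey sequence of order $Q$, multiplied by $Q^2$, and let $g$ be real, bounded and continuous. By \cite[Theorem 1.3]{AC}, the covariance of $g(d_i)$ and $g(d_{i+j})$ has a limit as $Q\to\infty$, namely the $j$-th covariance of $g(1/ab)$ under $T$. By the Main Theorem, these limits are the Fourier coefficients of an integrable function.
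\end{remark}

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ when both $X\lesssim Y$ and $Y\lesssim X$. The integer $k$ is always assumed large, and implied constants never depend on it.

\section{Abstract conditions}

\subsection{Preliminary assumptions}

Let $U$ be a unitary operator and let $\|f\|\le1$. Write
\[
c(j)=\langle U^jf,f\rangle=\int_\T e^{-ij\lambda}\,d\mu_f(\lambda),\qquad \T=\R/2\pi\Z,\qquad z=e^{i\lambda},
\]
and normalize $d\lambda$ to have mass $1$. Put
\[
P(\lambda,y)=1+\sum_jc(j)e^{-|j|y}z^j,\qquad P_k=P(\cdot,2^{-k}),
\]
\[
P_k^*=\max\{P_i:\ k-7\log_2k\le i\le k-2\log_2k\}.
\]
The function $P\ge1$ is harmonic and $\int P\,d\lambda\le2$. The standard bounds for the Poisson kernel give, for $0<y\le1$,
\begin{equation}\label{harnack}
y|\nabla P|\le P\lesssim 1/y,\qquad P(\lambda,y)\lesssim(1+|\lambda-\lambda'|/y)^2P(\lambda',y).
\end{equation}

Let $\mathcal C$ be the set of functions $\varphi$ supported in $[1,4]$ with $\|\varphi\|_{C^2}\le1$, and set
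\[
\Delta_{k,\varphi}(\lambda)=\sum_j\varphi(2^{-k}j)\,c(j)z^j.
\]
We use the Carlson--Beurling inequality for finitely supported sequences,
\begin{equation}\label{CB}
\Big\|\sum a_jz^j\Big\|_{L^1}\lesssim\|(a_j)\|_2^{1/2}\,\|(a_j-a_{j-1})\|_2^{1/2}.
\end{equation}
It shows in particular that $\|\Delta_{k,\varphi}\|_{L^1}\lesssim1$.

Finally, let $\Phi(x,p)=x^2/(p+x)$ for $x\ge0$, $p>0$. This function is convex and increasing in $x$, and decreasing in $p$. It changes by a bounded factor when $x$ and $p$ do, and it satisfies
\begin{equation}\label{Phi}
\Phi(x+x',p)\le 2x^2/p+2x',\qquad x\le\theta p/2+3\Phi(x,p)/\theta\quad(0<\theta\le1).
\end{equation}

\begin{theorem}\label{abstract}
Let $I\subset\T$ be a closed arc and let $0<\gamma\le1/2$. Suppose that
\begin{equation}\label{cond}
\int_I\Phi(|\Delta_{k,\varphi}|,P_k^*)\,d\lambda\le Ak^{-1-\gamma}\qquad\text{for all }k\ge k_0,\ \varphi\in\mathcal C.
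\end{equation}
Then the following hold.
\begin{itemize}
\item[(i)] The measure $\mu_f$ is absolutely continuous in the interior of $I$.
\item[(ii)] Let $\rho_f$ be its density, and let $\psi:\T\to[0,1]$ be smooth and supported in $I$. There is $C=C(A,\gamma,\psi)$ such that, for all integers $k_1\ge\max(1.1k_0,C)$,
\[
\Big(\int\psi\,|\rho_f-c(0)|\,d\lambda\Big)^2\le C\sum_{j\ne0}|c(j)|^2e^{-2^{-k_1}|j|}+Ck_1^{-\gamma/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The link between relative square functions, entropy and absolute continuity is classical; see \cite{FKP,LN}. The form \eqref{cond} allows errors that are small only in $L^1$, and it allows comparison with coarser scales. We need both features.
\end{remark}

\begin{proof}
\emph{Step 1.} Let $2^{-k-1}\le y\le2^{-k}$. Then
\[
y|\nabla P|=2\Big|\sum_{j>0}yj\,e^{-yj}c(j)z^j\Big|.
\]
A smooth dyadic partition of unity writes this sum as $C\sum_m2^{-|m|}\Delta_{k+m,\varphi_m}$ with $\varphi_m\in\mathcal C$. The terms with $|m|>\frac32\log_2k$ have total $L^1$ norm $O(k^{-3/2})$. For the other terms,
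\[
P^*_{k+m}\le Q_k:=\max\{P_i:k-9\log_2k\le i\le k\}.
\]
Suppose that $k-\frac32\log_2k\ge k_0$. By \eqref{cond} and convexity, first in $m$ and then in $y$,
\begin{equation}\label{grad}
\int_I\Phi(y|\nabla P|,Q_k)\,d\lambda\lesssim k^{-1-\gamma},\qquad
\int_I\Phi(|P_{k+1}-P_k|,Q_k)\,d\lambda\lesssim k^{-1-\gamma}.
\end{equation}

\emph{Step 2.} We now replace $Q_k$ by $P_k$. Fix $k\ge k_1$, and put
\[
\theta=1/\log k,\qquad\hat P_j=\max_{0\le i\le j}(1-\theta)^{j-i}P_i,\qquad g_j=\hat P_j-P_j.
\]
For $0.95k\le j\le k$ we have $Q_j\lesssim\hat P_j$ and $\int g_j\lesssim k$, and \eqref{grad} holds with $j$ in place of $k$. Let $x_j=|P_{j+1}-P_j|$. By \eqref{Phi} and the bound $g_j\le\hat P_j$,
\[
g_{j+1}\le(g_j-\theta\hat P_j+x_j)_+\le(1-\theta/2)g_j+3\Phi(x_j,\hat P_j)/\theta.
\]
Iterating from $j=\lceil0.95k\rceil$ gives $\int_Ig_k\lesssim k^{-1-\gamma}\log^2k$.

Let $2^{-k-1}\le y\le2^{-k}$, so that $P\asymp P_k$. Where $g_k\le P_k$ we have $Q_k\lesssim P$, and hence $y^2|\nabla P|^2/P\lesssim\Phi(y|\nabla P|,Q_k)$. Elsewhere $y^2|\nabla P|^2/P\le P\lesssim g_k$. Therefore
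\begin{equation}\label{fisher}
\int_Iy^2\frac{|\nabla P|^2}{P}\,d\lambda\lesssim k^{-1-\gamma}\log^2k .
\end{equation}

\emph{Step 3.} Let $p_0=1+c(0)$ and $\Psi(x)=x\log(x/p_0)-x+p_0$. Then
\[
(\sqrt x-\sqrt{p_0})^2\le\Psi(x)\le(x-p_0)^2.
\]
Put $\mathcal E(y)=\int\psi\,\Psi(P(\lambda,y))\,d\lambda$. The Laplacian of $\Psi(P)$ is $|\nabla P|^2/P$, so
\[
\mathcal E''(y)=\int\psi\frac{|\nabla P|^2}{P}-\int\psi''\Psi(P)\le\int_I\frac{|\nabla P|^2}{P}+C\log\frac2y .
\]
Let $y_1=2^{-k_1-1}$ and $0<y<y_1$. Expand $\mathcal E(y)$ and $\mathcal E(2y_1)$ about $y_1$ by Taylor's formula, and eliminate $\mathcal E'(y_1)$. Since $\mathcal E\ge0$, this and \eqref{fisher} give
\[
\mathcal E(y)\le2\mathcal E(y_1)+\int_0^{2y_1}t\,\mathcal E''(t)_+\,dt
\le2\sum_{j\ne0}|c(j)|^2e^{-2y_1|j|}+Ck_1^{-\gamma/2}.
\]
Thus the functions $\psi P(\cdot,y)$ are uniformly integrable as $y\to0$, which proves (i). By Cauchy--Schwarz, $(\int\psi|P-p_0|)^2\lesssim\mathcal E(y)$. Fatou's lemma now gives (ii).
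\end{proof}

\section{Application to the BCZ map}

Throughout this section
\[
n=2^k,\qquad\delta=10^{-3},
\]
and $\p$ denotes a prime. We fix $c_*>0$. In Sections 3.2 and 3.3, $z$ satisfies $|z|=1$ and $|z-1|\ge c_*$. Constants may depend on $c_*$. A quantity is \emph{negligible} if it is $O(k^{-A})$ for every $A$.

\subsection{Orbits and lattice points}

The coordinates $w=1/a$ and $\xi=b/a\in(w-1,w]$ identify $\Omega$ with $[1,\infty)\times\R/\Z$, and $\vol=2w^{-3}\,dw\,d\xi$. For $v=(p,q)$ put $L_\xi(v)=q\xi-p$. The lattice with basis $(a,0)$, $(b,1/a)$ consists of the points $(L_\xi(v)/w,\,qw)$ with $v\in\Z^2$.

The \emph{list} of $x=(w,\xi)$ is the sequence $v_1,v_2,\dots$ of primitive vectors with $q\ge1$ and $0<L_\xi(v)\le w$. It is ordered by increasing $p/q$, or equivalently by increasing slope
\[
\sigma(v)=\frac{w^2q}{L_\xi(v)}=\frac{w^2}{\xi-p/q}.
\]
Put $v_0=(-1,0)$. By \cite[Theorem 1.1]{AC}, the returns to the section occur at the times $\sigma(v_j)$, and
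\begin{equation}\label{orbit}
\begin{gathered}
T^jx=\big(L_\xi(v_j)/w,\ L_\xi(v_{j+1})/w\big),\\
\det(v_j,v_{j+1})=-1,\qquad\sigma(v_{j+1})-\sigma(v_j)\ge1.
\end{gathered}
\end{equation}

Let $K$ be a parallelogram of area $|K|$, translated so that its center is $0$. Let $1/\Lambda(K)\le1/J(K)$ be the successive minima of $\Z^2$ in the norm with unit ball $K$. By Minkowski's second theorem, $|K|/4\le\Lambda J\le|K|/2$. The minima are attained on a basis of $\Z^2$, the \emph{reduced basis}. In its coordinates, $K$ contains a $\Lambda\times J$ rectangle and is contained in a $4\Lambda\times4J$ rectangle. We will use the following facts. The first two follow from this description, and the third from summing over $q$.
\begin{itemize}
\item[(G1)] If $\epsilon J(K)\ge1$, every translate of $\epsilon K$ contains $O(\epsilon^2|K|)$ lattice points.
\item[(G2)] The set $(4J(K)/|K|)\,K$ contains a nonzero lattice point.
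\item[(G3)] For $y<1$, the set of $\xi\in\R/\Z$ for which some $v\in\Z^2\setminus\{0\}$ has $|q|\le Q$ and $|L_\xi(v)|\le y$ has measure at most $2Qy$.
\end{itemize}

\begin{lemma}\label{sieve}
Take an $X\times Y$ rectangle of lattice points in any basis of $\Z^2$, with $X\ge Y$. Remove one coset of $\p\Z^2$ for each $\p\le\Lambda'$, where $\Lambda'\ge20$. If $Y/\log\log\Lambda'$ and $XY/\Lambda'$ exceed an absolute constant, then at least $XY/2$ points remain.
\end{lemma}

\begin{proof}
Each coset removes at most $(X/\p+1)(Y/\p+1)$ points. Now use $\sum\p^{-2}<0.46$ and $\sum_{\p\le\Lambda'}\p^{-1}\lesssim\log\log\Lambda'$.
\end{proof}

\begin{lemma}\label{length}
For each $w\in[1,k+1]$, we have $\sigma(v_{6n})\le300n$ for all $\xi$ outside a set of measure $O(k^2/n)$.
\end{lemma}

\begin{proof}
Let $K=\{|q|\le300n/w,\ |L_\xi|\le w\}$, so that $|K|=1200n$. By (G2) and (G3), $J(K)\ge k$ outside a set of measure $O(k^2/n)$.

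The set $\{0\le q\le150n/w,\ w/2\le L_\xi\le w\}$ is a translate of $K/4$ on which $\sigma\le300n$. Its interior contains a rectangle of lattice points with sides at least $\Lambda/5$ and $J/5$. By Lemma \ref{sieve}, at least $\Lambda J/50\ge6n$ of these points are divisible by no $\p\le2\Lambda$. Their reduced coordinates are at most $2\Lambda$ in size, so they are primitive.
\end{proof}

\subsection{Cancellation from primitivity}

Call $v\in\Z^2$ \emph{rough} if no $\p\le k^{20}$ divides both of its coordinates. Let $e_1,e_2$ be any basis of $\Z^2$, and let $H\ge n^{1/10}$ be an integer. Let $e$ be uniformly distributed on
\begin{equation}\label{box}
\{ie_1+je_2:\ 0\le i,j<H\}.
\end{equation}

\begin{proposition}\label{arith}
Let $K$ be a parallelogram with $|K|\le k^3$, and let $0<\epsilon\le1$ satisfy $\epsilon^2J(K)\ge k^\delta$. Let $\omega:\Z^2\to\Z$ be supported on $O(k^{2-\delta})$ points of $K$. Suppose that $\omega$ is constant on each of two translates of $\epsilon K$, with values that differ by $1$. Then
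\[
\Big|\E_e\,z^{\sum_v\omega(v)\one[v+e\ \mathrm{rough}]}\Big|\le\exp(-k^{\delta/2}).
\]
\end{proposition}

\begin{proof}
Let $f$ be the random variable in the statement. In the \emph{independent model}, the residues $e\bmod\p$ are independent and uniform. We say that $\p$ \emph{deletes} $v$ if $v+e\in\p\Z^2$.

\emph{Step 1: passage to the independent model.} We use a truncation as in Brun's sieve. Call $\p$ large if $k^{1-\delta/4}<\p\le k^{20}$. Let $h$ be the number of large primes that delete a point of the support of $\omega$. In the independent model $\E h\lesssim k^{1-3\delta/4}$.

For a set $\mathcal D$ of large primes, define $f_{\mathcal D}$ like $f$, but ignoring the large primes outside $\mathcal D$. Put
\[
g_{\mathcal D}=\sum_{\mathcal D'\subset\mathcal D}(-1)^{|\mathcal D\setminus\mathcal D'|}f_{\mathcal D'}.
\]
Then $f=\sum_{\mathcal D}g_{\mathcal D}$ and $|g_{\mathcal D}|\le2^{|\mathcal D|}$. Moreover, $g_{\mathcal D}=0$ unless every prime of $\mathcal D$ deletes a point of the support.

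Let $B=\lfloor k^{1-\delta/2}\rfloor$ and $f'=\sum_{|\mathcal D|\le B}g_{\mathcal D}$. If $h\le B$ then $f=f'$. If $j\le B+1\le h$ then $\binom hj\le\binom{B+1}j\binom h{B+1}$. So in all cases
\[
|f-f'|\le3^{B+1}\binom h{B+1}.
\]
In the independent model, the right side has expectation at most
\[
(3\,\E h)^{B+1}/(B+1)!\le\exp(-B).
\]
Both $f'$ and the right side are sums of $\exp(o(k))$ terms of size $\exp(o(k))$. Each term depends only on $e$ modulo an integer
\[
d\le4^{k^{1-\delta/4}}k^{20(B+1)}=\exp(o(k)).
\]
The law of $e\bmod d$ is within $O(d/H)$ of uniform in total variation. Hence passing to the independent model changes $\E f$ by $O(\exp(-B))$.

\emph{Step 2: the independent model.} Let $\Lambda'=20\Lambda(K)$, so that $k^\delta\le\Lambda'\lesssim k^3$. The set $K$ has at most $\Lambda'^2/16$ lattice points, and they are distinct modulo every $\p>\Lambda'$.

On one of the two translates, the value $\omega_0$ of $\omega$ satisfies $|z^{\omega_0}-1|\ge c_*/2$. In particular $\omega_0\ne0$, so the lattice points of this translate lie in $K$. Condition on the residues for $\p\le\Lambda'$. By Lemma \ref{sieve}, the set $\mathcal G$ of lattice points of this translate that are not yet deleted has cardinality $g\gtrsim\epsilon^2\Lambda J\gtrsim k^\delta\Lambda'$.

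For each $\Lambda'<\p\le k^{20}$, condition also on which point of $K\setminus\mathcal G$ it deletes, if any. These primes remain independent. Each deletes at most one point of $\mathcal G$, and it deletes any given point with a probability $\theta_\p$ that is either $0$ or in $[\p^{-2},2\p^{-2}]$. Now $f$ is a constant of modulus one times $z^{\omega_0Z}$, where $Z$ counts the points of $\mathcal G$ that are never deleted.

The events $\theta_\p=0$ are independent, and each has probability at most $1/16$. Let $\Pi\gtrsim k^\delta/\log k$ be the number of primes in $(\Lambda',2\Lambda']$. With probability at least $1-2^{-\Pi}$, at least half of them have $\theta_\p\ne0$. In that case $\Theta=\sum\theta_\p$ satisfies $g\Theta\gtrsim k^\delta/\log k$. We always have $\Theta\lesssim1/\Lambda'$ and $g\theta_\p\le1/8$.

Put $\pi_j=\prod(1-j\theta_\p)$ for $j=1,2$. Since $\pi_1^2-\pi_2\le\sum\theta_\p^2$,
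\[
\operatorname{Var}Z=g\pi_1(1-\pi_1)-g(g-1)(\pi_1^2-\pi_2)\ge g\Theta/2-g\Theta/8 .
\]

We claim that $Z$ has the law of a sum of independent Bernoulli variables, as is familiar for occupancy problems \cite{VM}. Its generating polynomial is obtained from $x^g$ by the successive operations
\[
F\mapsto F+\theta(1-x)F'=\theta(1-x)^{1+1/\theta}\big((1-x)^{-1/\theta}F\big)',
\]
one for each nonzero $\theta=\theta_\p$. Since $g<1/\theta$, the function $(1-x)^{-1/\theta}F$ tends to $0$ at $-\infty$. By Rolle's theorem, each operation preserves the property of having $g$ roots in $(-\infty,0]$. This proves the claim.

It follows that
\[
|\E z^{\omega_0Z}|\le\exp\big(-\tfrac12|z^{\omega_0}-1|^2\operatorname{Var}Z\big).
\]
The proposition follows, since $k^\delta/\log k$ is much larger than $k^{\delta/2}$.
\end{proof}

We will combine this with a standard form of Khintchine's inequality; see \cite{Pie}.

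\begin{lemma}\label{khin}
Fix an integer $r\ge1$. Let $Y_1,\dots,Y_Q$ be bounded random variables such that
\[
|\E\,Y_{i_1}\overline{Y_{i_2}}\cdots Y_{i_{2r-1}}\overline{Y_{i_{2r}}}|\le\epsilon
\]
whenever some index occurs exactly once. Then
\[
\Big\|\sum Y_i\Big\|_{2r}\lesssim\Big(\sum\|Y_i\|_{2r}^2\Big)^{1/2}+Q\epsilon^{1/2r}.
\]
\end{lemma}

\begin{proof}
Expand the $2r$-th power. Group the terms in which no index occurs exactly once by their pattern of equal indices. Apply H\"older's inequality, and use $\sum a_i^j\le(\sum a_i^2)^{j/2}$ for $j\ge2$.
\end{proof}

\subsection{Averaging over nearby orbits}

Let $M$ be the power of $2$ in $[k^{2+20\delta},2k^{2+20\delta})$, and set
\[
\tau=\lceil k^{21\delta}\rceil^{-1},\qquad M_0=\tau M\lesssim k^{2-\delta},\qquad\varepsilon=k^{-1/6},
\]
\[
R=\lceil k^\delta\rceil,\qquad D=k^{1+10\delta},\qquad C_1=10^3,\qquad r=10^4 .
\]
Fix an integer $1\le m\le k$ and put $N=n/m$. All estimates are uniform in $m$.

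Given $x_0=(w_0,\xi_0)$ with $w_0\in[m,m+1)$, and given $q_0\in[0,N]$, define area-preserving coordinates on the $(p,q)$-plane by
\[
t(v)=(q-q_0)/N,\qquad u(v)=N(L_{\xi_0}(v)-w_0).
\]
Identify $\ell=(s,\eta)\in[0,M]^2$ with the line $u=\ell(t)=s+\eta t$. Distances between lines are measured in the maximum norm of $(s,\eta)$. Define the perturbed point
\[
x_\ell=(w_\ell,\xi_\ell)=\Big(w_0+\frac{s-\eta q_0/N}{N},\ \xi_0-\frac{\eta}{N^2}\Big).
\]
A direct computation gives
\begin{equation}\label{line}
L_{\xi_\ell}(v)\le w_\ell\iff u(v)\le\ell(t(v)).
\end{equation}
Let
\[
K=\{|t|\le C_1,\ |u|\le2C_1M\},\qquad
\mathcal T=t(K\cap\Z^2)\cup\big(M^{-1}\Z\cap[-C_1,C_1]\big).
\]
For $t<t'$ and measurable $E\subset[0,M]^2$, put
\[
\kappa_\ell(t,t')=\sum_{\substack{v\in K\ \mathrm{primitive}\\t<t(v)\le t'}}\big(\one[u(v)\le\ell(t(v))]-\one[u(v)\le0]\big),
\]
\[
Z_E(t,t')=\int_Ez^{\kappa_\ell(t,t')}\,ds\,d\eta .
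\]

We exclude the directions that are too close to a rational one. Let
\[
\mathcal B_h=\{\xi:\ \text{some }v\in\Z^2\setminus\{0\}\text{ has }|q|\le NR^4/h,\ |L_\xi(v)|\le R^4/N\}.
\]
These sets decrease with $h$, and $|\mathcal B_h|\le2R^8/h$ by (G3). Let
\[
G=\{\ell\in[0,M]^2:\xi_\ell\notin\mathcal B_D\},\qquad
\mathcal H(t)=\sup_{|z-1|\ge c_*}\ \sum_{\substack{t'\in\mathcal T\\t'\ge t+1/5}}\Big|\frac{Z_G(t,t')}{M^2}\Big|^2 .
\]

\begin{proposition}\label{kernel}
If $(w_0,\xi_0,q_0)$ is uniformly distributed in $[m,m+1)\times[0,1)\times[0,N]$, then
\[
\E\Big[\one[J(K)\ge k^{2/5}]\sum_{t\in\mathcal T}\mathcal H(t)\Big]\lesssim Mk^{-1-\delta}.
\]
\end{proposition}

\begin{proof}
The number $J(K)$ depends only on $\xi_0$. When $J(K)\ge k^{2/5}$, (G1) gives $|\mathcal T|\lesssim M$, so the sum is $O(M^2)$. We may therefore ignore events of probability $O(M^{-2})$.

\emph{Step 1: a random translation.} For fixed $\xi_0$, the center $o$ of $K$ is uniform in a parallelogram $K'$ of area $N$. So a given $v$ lies in $K$ with probability $O(M/N)$, and it can do so only if $|q|\lesssim N$ and $|L_{\xi_0}(v)|\le k+2$. For $\p>k^{20}$, the number of such $v$ in $\p\Z^2\setminus\{0\}$ has $\xi_0$-average $O(Nk/\p^2)$. Thus $K$ contains a rough point that is not primitive with probability $O(Mk^{-19})$. We may replace ``primitive'' by ``rough'' in the definition of $\kappa_\ell$.

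By (G2) and (G3), $J(K')\ge N^{1/4}$ outside a set of $\xi_0$ of measure $O(N^{-1/2})$. Take $e$ as in \eqref{box}, with the reduced basis of $K'$ and $H=\lfloor N^{1/8}\rfloor$. The laws of $o$ and $o+e$ differ by $O(N^{-1/8})$ in total variation. Replacing $o$ by $o+e$ leaves $\mathcal T$, $G$ and the coordinates of the lattice points in $K$ unchanged. Its only effect is to replace ``$v$ rough'' by ``$v+e$ rough''.

We make this replacement, and fix $\xi_0$, $o$, $z$ and $t\in\mathcal T$. Until Step 4, all norms and expectations are with respect to $e$.

We will use the following \emph{separation property}. Suppose that a line $\ell_1$ has distance at least $\rho$ from each of at most $4r$ other lines. The set of points of $[-C_1,C_1]$ over which one of these lines is within $c'\rho$ of $\ell_1$ is an interval of length $O(c')$. Hence, for a small constant $c'$, the interval $(t,t+1/5)$ has a subinterval of length $\gtrsim1$ over which they all stay at distance at least $c'\rho$ from $\ell_1$. Over this subinterval, take the two parallelograms of height $c'\rho$ directly above and below $\ell_1$. A signed sum of the indicators of the half-planes below all the lines is constant on each parallelogram, and its two values differ by $1$.

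\emph{Step 2: squares of side $M_0$.} Let $\nu$ be the measure on $[0,M]^2$ with density
\[
\sum_hh^2\,\one[\xi_\ell\in\mathcal B_h],
\]
where $h$ runs over the numbers $M_0R^{-j}<D$ with $0\le j\le3/\delta$. This density depends on $\eta$ but not on $s$. Its average over $\xi_0$ is $O(DR^8)$.

Cut $[0,M]^2$ into $\tau^{-2}$ squares of side $M_0$. We claim that if $E\subset G$ lies in one of these squares, and $t+1/5\le t'\le C_1$, then
\begin{equation}\label{local}
\|Z_E(t,t')\|_{4r}^2\lesssim\nu(E)+\text{negligible}.
\end{equation}

For a square $S$ with side $h\le M_0$ and center $\ell_S$, let
\[
K_S=\{|t|\le C_1,\ |u-\ell_S(t)|\le C_1h\}\subset K.
\]
Over $[-C_1,C_1]$, all lines of $S$ lie in $K_S$. Starting from the square containing $E$, subdivide $S$ into $R^2$ equal squares whenever $J(K_S)\ge R^4$, and stop otherwise. Since $J(K_S)^2\lesssim h$, this process ends within $3/\delta$ generations.

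Suppose that $S$ is subdivided. Split its children into four classes, so that distinct children in one class have distance at least $h/R$. Consider a product of $4r$ factors $Z_{E\cap S'}$, alternately conjugated, with all $S'$ in one class and with some $S'$ occurring exactly once. This product is an integral over lines $\ell_1,\dots,\ell_{4r}$ of the random variable of Proposition \ref{arith}, with
\[
\omega(v)=\one[t<t(v)\le t']\sum_i(-1)^{i+1}\one[u(v)\le\ell_i(t(v))].
\]
The signs sum to zero, so $\omega$ is supported in $K_S$. By (G1), $K_S$ has $O(M_0)$ lattice points. The separation property gives two translates of $\epsilon K_S$, with $\epsilon\asymp1/R$, on which $\omega$ takes constant values differing by $1$. Also $\epsilon^2J(K_S)\gtrsim R^2$. By Proposition \ref{arith}, the product has negligible expectation. Lemma \ref{khin} gives
\[
\|Z_{E\cap S}\|_{4r}^2\lesssim\sum_{S'}\|Z_{E\cap S'}\|_{4r}^2+\text{negligible},
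\]
where $S'$ runs over the children of $S$.

Suppose instead that the process stops at $S$. By (G2), there is a lattice vector $v\ne0$ with
\[
|q|\le\frac{NR^4}{C_1h},\qquad\Big|NL_{\xi_0}(v)-\frac{\eta_Sq}{N}\Big|\le\frac{R^4}{C_1},
\]
where $\eta_S$ is the slope of $\ell_S$. Hence $\xi_\ell\in\mathcal B_h$ for every $\ell\in S$. If $h\ge D$, then $E\cap S$ is empty. If $h<D$, then
\[
|Z_{E\cap S}|^2\le h^2|E\cap S|\le\nu(E\cap S).
\]
The number of generations is bounded, so \eqref{local} follows.

\emph{Step 3: pairs of squares.} Now let $S,S'$ be squares of side $M_0$, and put $a_S^2=\nu(S)+1$. Write
\[
\Sigma(S,S')=\sum_{t'\in\mathcal T,\ t'\ge t+1/5}Z_{G\cap S}(t,t')\,\overline{Z_{G\cap S'}(t,t')}.
\]
By \eqref{local}, we always have $\|\Sigma(S,S')\|_{2r}\lesssim Ma_Sa_{S'}$. We claim that if $S$ and $S'$ do not touch, then
\begin{equation}\label{far}
\|\Sigma(S,S')\|_{2r}\lesssim(\varepsilon/\tau)^{1/2}Ma_Sa_{S'}.
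\end{equation}

Cover the range of $t'$ by consecutive intervals $\beta$ of length $\varepsilon$, with left endpoints $t_\beta$. Covering by translates of $\varepsilon K$ or $\tau K$ and using (G1), we see the following.
\begin{itemize}
\item Each $\beta$ contains $O(\varepsilon M)$ points of $\mathcal T$.
\item Each of $K_S$ and $K_{S'}$ contains $O(M_0)$ lattice points. So does the part of $K$ over any interval of length $\tau$.
\end{itemize}
Note also that $\varepsilon^2J(K)\ge k^{1/15}$. So Proposition \ref{arith} applies to $K$ with any $\epsilon\asymp\varepsilon$.

Put $h_*=40r\varepsilon M$. For a given $\beta$, cut $G\cap S$ into the sets $E_j$ on which $jh_*\le\ell(t_\beta)<(j+1)h_*$. Cut $G\cap S'$ into sets $E'_j$ in the same way. For $t'\in\beta$, write
\[
Z_{G\cap S}\overline{Z_{G\cap S'}}=X(t')+Y(t'),\qquad X(t')=\sum_{|j-j'|\le1}Z_{E_j}\overline{Z_{E'_{j'}}}.
\]

We first estimate $X(t')$. Fix $j'-j$ and the parity of $j$, and apply Lemma \ref{khin} to the sum over $j$. A product of $2r$ terms involves lines $\ell_i\in S$ and $\ell_i'\in S'$, with the weight
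\begin{equation}\label{weight}
\omega(v)=\sum_{i=1}^{2r}(-1)^{i+1}\one[t<t(v)\le t_i']\Big(\one[u(v)\le\ell_i(t(v))]-\one[u(v)\le\ell_i'(t(v))]\Big).
\end{equation}
Here all $t_i'$ equal $t'$, so $\omega$ is supported in $K_S\cup K_{S'}$. If some $j$ occurs exactly once, the corresponding line $\ell_i$ has distance $\gtrsim\varepsilon M$ from all the other lines. By the separation property and Proposition \ref{arith}, the product has negligible expectation. Since the density of $\nu$ does not depend on $s$, we have $\nu(E_j)\lesssim(\varepsilon/\tau)\nu(S)$. Lemma \ref{khin} and \eqref{local} therefore give
\[
\|X(t')\|_{2r}^2\lesssim\sum_{|j-j'|\le1}\nu(E_j)\nu(E_{j'}')+\text{negligible}\lesssim(\varepsilon/\tau)a_S^2a_{S'}^2 .
\]
This bounds the contribution of $X$ to \eqref{far}. It also shows that $\|Y(t')\|_{2r}\lesssim a_Sa_{S'}$.

Next put $Y_\beta=\sum_{t'\in\mathcal T\cap\beta}Y(t')$. Split the intervals $\beta$ into $O(1/\tau)$ groups, each consisting of pairwise non-adjacent intervals inside one interval of length $\tau$. Consider a product of $2r$ factors $Y_\beta$ from one group. Its weights again have the form \eqref{weight}, where now the $t_i'$ may differ. Over $(t,\min t_i']$, the support of $\omega$ lies in $K_S\cup K_{S'}$. The rest of the support lies over an interval of length $\tau$. So the support has $O(M_0)$ points.

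Suppose that some $\beta$ occurs exactly once, say for $i=1$. Then $|t_i'-t_1'|\ge\varepsilon$ for $i\ne1$. By the definition of $Y$,
\[
|\ell_1(t_1')-\ell_1'(t_1')|\ge h_*-\varepsilon M.
\]
The values of the $4r$ lines at $t_1'$ therefore leave a gap of length at least $10\varepsilon M$ between $\ell_1(t_1')$ and $\ell_1'(t_1')$. Let $u_*$ be its midpoint. All slopes are at most $M$, so no line meets the rectangle
\[
(t_1'-\varepsilon,\,t_1'+\varepsilon)\times(u_*-4\varepsilon M,\,u_*+4\varepsilon M).
\]
The weight $\omega$ is constant on the left half and on the right half of this rectangle, and the two values differ by $1$. Each half contains a translate of $\epsilon K$ with $\epsilon\asymp\varepsilon$. So the product has negligible expectation.

By Lemma \ref{khin}, the sum of the $Y_\beta$ over one group has norm
\[
O\big((\tau/\varepsilon)^{1/2}\,\varepsilon M\,a_Sa_{S'}\big).
\]
Summing over the groups proves \eqref{far}.

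\emph{Step 4: conclusion.} Each square touches at most nine squares, and $(\sum a_S)^2\le\tau^{-2}\sum a_S^2$. Since $\varepsilon^{1/2}\tau^{-5/2}\lesssim1$, Step 3 gives
\[
\Big\|M^{-4}\sum_{t'}|Z_G(t,t')|^2\Big\|_{2r}\lesssim M^{-3}\sum_Sa_S^2=M^{-3}\big(\nu([0,M]^2)+\tau^{-2}\big).
\]
The function inside the norm has derivative $O(M^2)$ in $\lambda$. Up to an error $O(1/M)$, its supremum over $z$ is thus a maximum over $O(M^3)$ fixed points. The expectation of this maximum is at most $O(M^{3/2r})\lesssim k^\delta$ times the bound above.

Finally, sum over the $O(M)$ values of $t$, and average over $o$ and $\xi_0$. The result is
\[
O\big(M\cdot k^\delta DR^8/M+1\big)=O(Mk^{-1-\delta}).\qedhere
\]
\end{proof}

\subsection{Absolutely continuous spectrum}

Call $F:\Omega\to\mathbb C$ \emph{$n$-regular} if $|F|\le1$, if $F=0$ where $a\le n^{-1/20}$, and if
\[
|F(a,b)-F(a',b')|\le n^{1/2}|a-a'|+n^{7/4}|b/a-b'/a'|.
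\]
An $n$-regular function is $n'$-regular for every $n'\ge n$.

\begin{theorem}\label{ac}
Let $I\subset\T\setminus\{0\}$ be a closed arc. There is a constant $A$ such that, for all large $k$, every $2^k$-regular function $F$ satisfies the inequality in \eqref{cond} with $\gamma=\delta/2$. Both $A$ and the lower bound on $k$ depend only on $I$. Consequently, $U$ has purely absolutely continuous spectrum on $L^2_0(\Omega,\vol)$.
\end{theorem}

\begin{proof}
Choose a closed arc $I'\subset\T\setminus\{0\}$ that contains $I$ in its interior. Choose $c_*$ so that $|z-1|\ge c_*$ on $I'$.

\emph{Step 1: windows.} Let $W=n/M$, and cut $(0,5n]$ into the windows
\[
W_\alpha=(\alpha W,(\alpha+1)W],\qquad0\le\alpha<5M.
\]
For a sequence $f=(f_j)_{1\le j\le5n}$, put
\[
S_\alpha[f]=\sum_{j\in W_\alpha}f_jz^j,\qquad
B[f]=\frac1n\sum_d\varphi(d/M)\sum_{0\le\alpha<M}\overline{S_\alpha[f]}\,S_{\alpha+d}[f].
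\]
Write $\varphi$ as the integral of its Fourier transform, whose $L^1$ norm is $O(1)$. This separates the indices $\alpha$ and $\alpha+d$. Cauchy--Schwarz and Parseval then show that, for sequences bounded by $1$,
\begin{equation}\label{stable}
\|B[f]\|_{L^1}\lesssim1,\qquad\|B[f]-B[f']\|_{L^1}\lesssim n^{-1/2}\|f-f'\|_2 .
\end{equation}

Let $f^x_j=F(T^jx)$. By invariance of $\vol$,
\[
\int B[f^x]\,d\vol(x)=\sum_j\tilde\varphi(j/n)c(j)z^j,
\]
where $\tilde\varphi$ is the piecewise linear interpolant of $\varphi$ at the points of $M^{-1}\Z$. By \eqref{CB}, this differs from $\Delta_{k,\varphi}$ by $O(M^{-3/2})$ in $L^1$.

\emph{Step 2: exceptional points.} Choose $x_0$ according to $\vol$, and put $m=\lfloor w_0\rfloor$. Choose $q_0\in[0,N]$ and $\ell\in[0,M]^2$ uniformly. Let $v_i$ be the list of $x_0$. Call $(x_0,q_0)$ \emph{good} if
\[
1+n^{-1/2}\le w_0<k+1,\qquad\sigma(v_{6n})\le300n,\qquad J(K)\ge k^{2/5}.
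\]
By Lemma \ref{length}, (G2) and (G3), this fails with probability
\[
O(k^{-2}+k^{4/5}/M)=O(k^{-6/5}).
\]
The event $\ell\notin G$ has probability $O(R^8/D)=O(k^{-1-2\delta})$. On $\{w_0<k+1\}$, the laws of $x_\ell$ and $x_0$ differ by $O(kM/n)$ in total variation. By \eqref{stable},
\begin{equation}\label{discard}
\Delta_{k,\varphi}=\E\big[\one_{\mathrm{good}}\,\one_G(\ell)\,B[f^{x_\ell}]\big]+O_{L^1}(k^{-1-\delta}).
\end{equation}

\emph{Step 3: comparison of the two orbits.} Fix a good pair $(x_0,q_0)$. Consider the primitive vectors $v$ with $q\ge1$ whose fraction $p/q$ is at most that of $v_{6n}$. They satisfy
\[
\xi_0-p/q\ge w_0/(300N),\qquad\text{whereas}\qquad|\xi_\ell-\xi_0|\le M/N^2.
\]
So $L_{\xi_\ell}(v)>0$. If such a $v$ belongs to the list of $x_0$ or of $x_\ell$, then $q\le900N$. By \eqref{line}, if it belongs to exactly one of the two lists, then $v\in K$.

Put $t_i=(\sigma(v_i)/w_0-q_0)/N$ for $i\le6n$. These numbers lie in $[-1,300]$, and \eqref{orbit} gives
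\begin{equation}\label{spacing}
t_{i+1}-t_i\ge1/(2n).
\end{equation}
For $v\in K$ with $q\ge1$, the same expression $(\sigma(v)/w_0-q_0)/N$ equals $t(v)+O(M/N)$. So if $|t(v)-t_i|>n^{-1/2}$, then $v$ has a smaller fraction than $v_i$ exactly when $t(v)<t_i$.

Cut each window into \emph{blocks} of $W_0=n/M^3$ consecutive indices. Call a block $\{i_1,\dots,i_2\}$ \emph{dirty} if one of the following holds:
\begin{itemize}
\item it is the first or last block of its window;
\item the interval $[t_{i_1},t_{i_2+1}]$ is within $n^{-1/2}$ of $t(v)$ for some $v\in K\cap\Z^2$.
\end{itemize}
By \eqref{spacing}, each $v$ makes at most three blocks dirty. So there are $O(M)$ dirty blocks, containing $O(n/M^2)$ indices in total. A \emph{run} is a maximal interval of indices made of blocks that are not dirty. Each run lies in one window, and the runs do not depend on $\ell$.

For a run $\mathsf A$, let $t_{\mathsf A}$ be the largest element of $\mathcal T$ not exceeding $t_{\min\mathsf A}$. Distinct runs in one window are separated by some $t(v)$ with $v\in K\cap\Z^2$, so they have different values $t_{\mathsf A}$. Since $\mathcal T$ contains a grid of spacing $1/M$, \eqref{spacing} shows the following.
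\begin{itemize}
\item The map $\mathsf A\mapsto t_{\mathsf A}$ is at most three-to-one.
\item If $\mathsf A\subset W_\alpha$ and $\mathsf A'\subset W_{\alpha+d}$ with $d\ge M$, then $t_{\mathsf A'}\ge t_{\mathsf A}+1/5$.
\end{itemize}

Let $i$ belong to a run $\mathsf A$. Then $v_i$ and $v_{i+1}$ are also consecutive in the list of $x_\ell$. In that list $v_i$ has index $i+\kappa(\mathsf A)$, where $\kappa(\mathsf A)=O(M)$ depends on $\ell$, and
\[
\kappa(\mathsf A')-\kappa(\mathsf A)=\kappa_\ell(t_{\mathsf A},t_{\mathsf A'})\qquad\text{when $\mathsf A$ precedes $\mathsf A'$}.
\]
The end blocks are dirty, so $i+\kappa(\mathsf A)$ lies in the same window as $i$.

Write $T^ix_0=(a,b)$ and $T^{i+\kappa(\mathsf A)}x_\ell=(a',b')$. By \eqref{orbit},
\[
|a-a'|\lesssim\frac Mn,\qquad
\Big|\frac ba-\frac{b'}{a'}\Big|=\frac{|\xi_\ell-\xi_0|}{L_{\xi_0}(v_i)L_{\xi_\ell}(v_i)}\lesssim\frac M{n^2aa'}.
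\]
Since $F$ is $n$-regular, its values at these two points differ by $O(n^{-1/10})$.

Define $\tilde f_{i+\kappa(\mathsf A)}=F(T^ix_0)$ for $i$ in a run $\mathsf A$, and $\tilde f_j=0$ for all other $j$. Then $\|f^{x_\ell}-\tilde f\|_2\lesssim\sqrt n/M$, and
\[
S_\alpha[\tilde f]=\sum_{\mathsf A\subset W_\alpha}z^{\kappa(\mathsf A)}S_{\mathsf A},\qquad\text{where}\quad S_{\mathsf A}=\sum_{i\in\mathsf A}F(T^ix_0)z^i .
\]
The sums $S_{\mathsf A}$ do not depend on $\ell$. Use \eqref{stable} to replace $f^{x_\ell}$ by $\tilde f$ in \eqref{discard}, and integrate over $\ell$. We obtain
\begin{equation}\label{main}
\Delta_{k,\varphi}=\Delta'+O_{L^1}(k^{-1-\delta}),\qquad\Delta'=\frac1n\sum_{M\le d\le4M}\varphi(d/M)\Gamma_d,
\end{equation}
where
\[
\Gamma_d=\E\Big[\one_{\mathrm{good}}\sum_{\alpha<M}\ \sum_{\mathsf A\subset W_\alpha,\ \mathsf A'\subset W_{\alpha+d}}\frac{Z_G(t_{\mathsf A},t_{\mathsf A'})}{M^2}\,\overline{S_{\mathsf A}}\,S_{\mathsf A'}\Big].
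\]
Each $\Gamma_d$ is an average of products $\overline{S_\alpha[\tilde f]}S_{\alpha+d}[\tilde f]$. Its frequencies therefore lie in $((d-1)W,(d+1)W)$.

\emph{Step 4: the relative square estimate.} Let
\[
\bar P=\max\{P_i:W_0\le2^i\le W\}\le P_k^*,\qquad V_\alpha=\sum_{\mathsf A\subset W_\alpha}|S_{\mathsf A}|^2.
\]
By Parseval, $\int V_\alpha\,d\lambda\le W$.

Every run is a disjoint union of $O(\log k)$ dyadic intervals with lengths between $W_0$ and $W$. So $V_\alpha$ is at most $O(\log k)$ times the sum of $|\sum_iF(T^ix_0)z^i|^2$ over all such dyadic intervals in $W_\alpha$. For an interval of length $2^i$, the mean of this square is $2^i$ times a Fej\'er mean of $\mu_F$, which is $O(2^iP_i)$. Hence, for every $\lambda$,
\[
\E[\one_{\mathrm{good}}V_\alpha]\lesssim W\bar P\log^2k .
\]
Apply Cauchy--Schwarz first in $(\mathsf A,\mathsf A')$, and then in $\alpha$ and the expectation. For $\lambda\in I'$, this gives
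\[
\sum_d|\Gamma_d|^2\lesssim MW\bar P\log^2k\cdot\E\Big[\one_{\mathrm{good}}\sum_{\alpha<M}V_\alpha\sum_{\mathsf A\subset W_\alpha}\mathcal H(t_{\mathsf A})\Big].
\]
Divide by $\bar P$ and integrate in $\lambda$. The density of $w_0$ on $[m,m+1)$ is at most $2m^{-3}$, so Proposition \ref{kernel} yields
\begin{equation}\label{sumd}
\int_{I'}\sum_d\frac{|\Gamma_d|^2}{\bar P}\,d\lambda\lesssim M^2W^2k^{-1-\delta}\log^2k=n^2k^{-1-\delta}\log^2k .
\end{equation}
With the trivial bound $|Z_G|\le M^2$ in place of Proposition \ref{kernel}, the same argument bounds the integral over all of $\T$ by $O(n^2M\log^2k)$.

It remains to use the frequency supports. Take a Jackson kernel $\mathcal J\ge0$ of degree at most $W$, so that
\[
\mathcal J(\lambda)\lesssim W(1+W|\lambda|)^{-4},\qquad\mathcal J(\lambda)\gtrsim W\quad\text{for }|\lambda|\le1/W.
\]
Put $\varrho=\mathcal J*(\one_I/\bar P)$. By \eqref{harnack},
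\[
\varrho\gtrsim1/\bar P\ \text{ on }I,\qquad\varrho\lesssim1/\bar P\ \text{ on }\T,\qquad\varrho\lesssim1/(W\bar P)\ \text{ outside }I'.
\]
Moreover, $\int\Gamma_d\overline{\Gamma_{d'}}\varrho\,d\lambda=0$ when $|d-d'|\ge3$. Therefore
\[
\int_I\frac{|\Delta'|^2}{P_k^*}\lesssim\int|\Delta'|^2\varrho\lesssim\frac1{n^2}\sum_d\int|\Gamma_d|^2\varrho\lesssim k^{-1-\delta}\log^2k .
\]
Together with \eqref{main} and \eqref{Phi}, this proves the inequality in \eqref{cond}.

A Lipschitz function with $|F|\le1$ and compact support in the interior of $\Omega$ is $n$-regular for all large $n$. Such functions span a dense subspace of $L^2$. By Theorem \ref{abstract}, all spectral measures of $U$ are absolutely continuous on $\T\setminus\{0\}$. Since $T$ is ergodic \cite[Theorem 1.2]{AC}, functions of zero average have no spectral mass at $0$.
\end{proof}

\subsection{Maximal spectral type and multiplicity}

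As in \cite{FFK}, we construct arbitrarily many functions whose matrix of spectral densities has full rank. Here the functions are chosen at random, and we use the uniformity in Theorems \ref{abstract} and \ref{ac}.

\begin{theorem}\label{mult}
The spectral multiplicity of $U$ is infinite at Lebesgue almost every $\lambda$.
\end{theorem}

\begin{proof}
Fix $Q\ge1$ and a closed arc $I\subset\T\setminus\{0\}$. Let $n=2^{k_0}$, with $k_0\to\infty$, and put
\[
\rho=n^{-3/2},\qquad n'=n^{6/5},\qquad k_1=\lceil1.1k_0\rceil .
\]
Let $\chi(x)=\min(x,1-x)_+$. For each integer $i$ with $[i\rho,(i+1)\rho]\subset[1/2,1]$, put
\[
f_i(a,b)=(3a-2)_+\,\chi\Big(\frac b{a\rho}-i\Big).
\]
These functions are orthogonal, $\|f_i\|^2\asymp\rho$, and $c_0=\sum\|f_i\|^2\asymp1$. Let
\[
F_\alpha=\sum_i\pm f_i,\qquad1\le\alpha\le Q,
\]
with all signs independent and uniform. Every combination $\sum\zeta_\alpha F_\alpha$ with $\sum|\zeta_\alpha|\le1$ is $n$-regular.

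Put $\bar c(j)=\sum_i\langle U^jf_i,f_i\rangle$. By Bessel's inequality,
\begin{equation}\label{variance}
\E\big|\langle U^jF_\alpha,F_\beta\rangle-\delta_{\alpha\beta}\bar c(j)\big|^2\le2\sum_{i,i'}|\langle U^jf_i,f_{i'}\rangle|^2\lesssim\rho .
\end{equation}
We claim that
\begin{equation}\label{recurrence}
\sum_{0<j\le n'}\bar c(j)^2\longrightarrow0 .
\end{equation}

The number $\bar c(j)\ge0$ is at most the measure of the set of $x$ with the following properties: both $x$ and $T^jx$ have first coordinate at least $2/3$, and their ratios $\xi,\xi'\in[1/2,1]$ satisfy $|\xi-\xi'|\le\rho$. By Lemma \ref{length} at a dyadic scale comparable to $n'$, we may assume that $\sigma(v_j)\lesssim n'$ for all $j\le n'$. Indeed, the excluded set has measure $O(\log^2n/n')$, and so it contributes $O(\log^4n/n')$ to \eqref{recurrence}.

For such a point $x$ we have $v_1=(0,1)$. Write
\[
v_j=gv_0+qv_1,\qquad v_{j+1}=g'v_0+q'v_1,
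\]
where $gq'-g'q=1$ and $1\le q\lesssim n'$. Put $y=L_\xi(v_j)=g+q\xi$. Then $y\in[2/3,3/2]$ and $g'+q'\xi=y\xi'$. It follows that $q'=1/y+q\xi'$, and so
\[
g+q'=y+1/y+q(\xi'-\xi).
\]
The right side lies in $[2,13/6]$ up to an error $O(n'\rho)=o(1)$. The left side is an integer, so it equals $2$. Consequently
\[
q\mid(g-1)^2,\qquad|q\xi+g-1|=|y-1|\lesssim(q\rho)^{1/2}.
\]

Write $q=l^2q_*$ with $q_*$ squarefree. There are then $O(l)$ possible values of $g$, and each confines $\xi$ to an interval of length $O((\rho/q)^{1/2})$. For a given $x$, different $j$ give different pairs $(g,q)$. So the total measure, summed over $j$, is at most a constant times
\[
\rho^{1/2}\sum_{l^2q_*\lesssim n'}q_*^{-1/2}\lesssim(\rho n')^{1/2}\log n=o(1).
\]
This proves \eqref{recurrence}.

By \eqref{variance} and \eqref{recurrence}, and since $\rho n'\to0$, we can choose the signs so that
\[
\sum_{\alpha,\beta}\ \sum_{|j|\le n'}\big|\langle U^jF_\alpha,F_\beta\rangle-c_0\delta_{\alpha\beta}\delta_{j0}\big|^2\longrightarrow0 .
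\]
Also $\sum_{|j|>n'}e^{-2^{-k_1}|j|}\to0$.

Apply Theorem \ref{ac} and Theorem \ref{abstract}(ii) to the functions $(F_\alpha+\zeta F_\beta)/2$ with $\zeta^4=1$, and polarize. The $Q\times Q$ matrix of spectral densities of $F_1,\dots,F_Q$ then differs from $c_0\,\mathrm{Id}$ by $o(1)$ in $L^1(\psi\,d\lambda)$, for every fixed $\psi$ as in Theorem \ref{abstract}. So this matrix has rank $Q$ outside a subset of $I$ whose measure tends to $0$.

At almost every $\lambda$, its rank is at most the spectral multiplicity of $U$. The multiplicity is thus at least $Q$ almost everywhere on $I$. Since $Q$ and $I$ are arbitrary, the theorem follows.
\end{proof}

Theorems \ref{ac} and \ref{mult} together prove the Main Theorem.

\end{document}
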